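\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb}

\title[Regularity of the Density of States for Incommensurate Layers]{Regularity of the Electronic Density of States for Incommensurate Layers and Twisted Bilayer Graphene}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathcal{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Hh}{\widehat H}
\newcommand{\Ht}{\widetilde H}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\adj}{adj}
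\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{abstract}
We prove that the density of states of an incommensurate 2D bilayer is a function, and that it is $C^\infty$ in the sense of Whitney outside a set of energies of Hausdorff dimension zero. The same holds for the local density of states at every configuration, so the spectrum is purely absolutely continuous. We assume analytic hopping and a Diophantine twist, and treat two regimes. The first is weak coupling, at energies where the Fermi curves contain no line. The second is the atomistic model of twisted bilayer graphene in the Bistritzer--MacDonald scaling, with moir\'e coupling of any size outside a discrete set of magic values.

As applications we obtain error estimates without smearing for configuration quadrature, the kernel polynomial method and commensurate supercells.
\end{abstract}

\maketitle

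\section{Introduction}

For a periodic crystal, Bloch theory gives the density of states (DoS) as a function that is smooth between isolated Van Hove singularities. For two incommensurate layers, Massatt, Luskin and Ortner \cite{MLO} constructed the DoS as a measure and wrote it as an average of local densities of states (LDoS) over configurations. To discuss the pointwise accuracy of their algorithm they supposed that this measure has a Lipschitz or $C^2$ density. Such regularity cannot be taken for granted. Interlayer hopping couples each momentum to a dense set of other momenta, and quasi-periodic operators can have singular spectrum.

Later work on the DoS of these systems \cite{CCL,MCLO,CM,QWM} concerns smooth test functions, with errors that grow as the energy resolution is refined. The Bistritzer--MacDonald (BM) model \cite{BM} of twisted bilayer graphene is periodic. It describes the atomistic dynamics for long finite times \cite{WKML}, which does not determine the spectral type. Jauslin and Mastropietro \cite{JM} controlled the small divisors at the Dirac point, for the imaginary-time Green's function at weak coupling. Becker, Ge and Wittsten \cite{BGW} studied the spectral type of one-dimensional moir\'e models, and list absolutely continuous spectrum in two dimensions as an open question.

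Here we show that the integrated LDoS can be approximated to accuracy $\delta$ by piecewise polynomials whose degree and number of pieces are powers of $\log(1/\delta)$. It follows that the LDoS has a density, smooth in energy and configuration outside a zero-dimensional set of energies. For twisted bilayer graphene the coupling need not be small on the moir\'e scale, so the result applies to strongly flattened bands, arbitrarily close to a magic value. To our knowledge, even the existence of a density was open in both regimes.

The closest results concern quasi-periodic Schr\"odinger operators. In one dimension, KAM theory gives absolutely continuous spectrum \cite{El}, and Goldstein and Schlag \cite{GS} proved absolute continuity of the integrated DoS at positive Lyapunov exponent. For operators on $\mathbb Z^d$ with a one-dimensional phase, H\"older continuity is proved in \cite{CSZ}. In the continuum, an absolutely continuous component is known to exist at high energy \cite{KS,KPS}.

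Our proof works in momentum space \cite{MCLO} and has three parts. The first is a multiscale estimate of Green's functions. It follows the scheme of Bourgain, Goldstein and Schlag \cite{BGS}, developed in \cite{Bo,JLS,Liu}. The idea of counting resonances through the absence of line segments in the resonant set is due to Bourgain and Kachkovskiy \cite{BK}. We combine it with the incidence proof of Jarn\'{\i}k's lattice point bound (see \cite{Io}). The second part starts the induction for twisted bilayer graphene, by a version of Thomas's complex momentum argument \cite{Th} that is uniform over truncations. The third part passes from Green's functions to regularity. It uses a contour formula for the Fermi projection as in \cite{AG}, and an approximation of semialgebraic functions in the spirit of Yomdin \cite{Yo}.

\subsection*{Outline}
Section \ref{sec:main} defines the model and states the results. Section \ref{sec:num} gives their consequences for numerical methods. All proofs are in Section \ref{sec:proofs}.

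\section{Main Results}\label{sec:main}

\subsection{Tight-Binding Model}
Sheet $j\in\{1,2\}$ has a Bravais lattice $\R_j=A_j\mathbb Z^2$ with unit cell $\Gamma_j$, a reciprocal lattice $\R_j^*=2\pi A_j^{-T}\mathbb Z^2$ with unit cell $\Gamma_j^*$, and a finite set of orbitals $\A_j$. We take $\A_1\cap\A_2=\emptyset$ and write $j'=3-j$. For a shift $b\in\RR^2$ and a coupling $\lambda\in[-1,1]$, the self-adjoint operator $H(b)$ on $\ell^2(\R_1\times\A_1)\oplus\ell^2(\R_2\times\A_2)$ has the blocks
\[
H(b)_{RR'}=\begin{cases}h_j(R-R')&\text{for $R,R'$ on sheet $j$},\\ \lambda h(R-R'-b)&\text{for $R$ on sheet 1 and $R'$ on sheet 2}.\end{cases}
\]
The symbols of the hopping functions are the matrices
\[
\hat h_j(k)=\sum_{R\in\R_j}h_j(R)e^{-ik\cdot R},\qquad T(k)=(|\Gamma_1||\Gamma_2|)^{-1/2}\int_{\RR^2}h(x)e^{-ik\cdot x}dx .
\]

\begin{assumption}\label{as:an}
There are $\gamma,C_0>0$ such that $\hat h_j$ and $T$ are holomorphic for $|\im k|<\gamma$, and satisfy there $\|\hat h_j(k)\|\le C_0$ and $\|T(k)\|\le C_0e^{-\gamma|\re k|}$.
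\end{assumption}

This holds for exponentially decaying $h_j$ and for interlayer functions such as $\exp(-\sqrt{|x|^2+d^2}/r_0)$, where $d>0$ is the distance between the sheets.

\begin{assumption}\label{as:di}
There are $\kappa,\tau>0$ such that $|x-y|\ge\kappa|y|^{-\tau}$ for all $x\in\R_2^*$ and $y\in\R_1^*\setminus\{0\}$.
\end{assumption}

If we rotate one sheet and fix $\tau>2$, the angles violating this bound have measure $O(\kappa)$. Indeed, each $y$ can come close to $O(|y|)$ points $x$, and each pair excludes angles of measure $O(\kappa|y|^{-\tau-1})$. Thus almost every twist angle satisfies Assumption \ref{as:di}.

\subsection{Local Density of States}
For an orbital $\alpha\in\A_j$, the integrated LDoS is
\[
F_\alpha(b,E)=\big[\one_{(-\infty,E]}(H(b))\big]_{0\alpha,0\alpha}.
\]
It is $\R_{j'}$-periodic in $b$. The integrated DoS, obtained in \cite{MLO} as a thermodynamic limit, is
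\begin{equation}\label{eq:ids}
\N(E)=\nu\sum_{j=1}^2\sum_{\alpha\in\A_j}\int_{\Gamma_{j'}}F_\alpha(b,E)\,db,\qquad \nu^{-1}=|\A_1||\Gamma_2|+|\A_2||\Gamma_1|.
\end{equation}

\begin{definition}\label{def:tame}
The LDoS is \emph{tame} on a bounded open interval $I$ if each $F_\alpha$ is continuous on $\RR^2\times I$ and there are $C,c>0$ with the following property. For every $n\ge1$ there are a partition of $I$ into at most $n$ intervals and functions
\[
F_{\alpha,n}(b,E)=\sum_{p\in\R_{j'}^*,\ |p|\le n}e^{-ip\cdot b}f_{\alpha,n,p}(E)
\]
such that, in the interior of each interval, the $f_{\alpha,n,p}$ are polynomials of degree at most $n$ and $|F_\alpha-F_{\alpha,n}|\le Ce^{-n^c}$ for all $b$.
\end{definition}

We prove tameness in Theorems \ref{thm:weak} and \ref{thm:tbg}. First we state what it implies.

\begin{thm}\label{thm:reg}
Suppose that the LDoS is tame on $I$.

(1) For every $b$, the function $F_\alpha(b,\cdot)$ is absolutely continuous on $I$, with a density $\rho_\alpha(b,\cdot)$, and the spectrum of $H(b)$ in $I$ is purely absolutely continuous.

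(2) There are compact sets $I_1\subset I_2\subset\dots\subset I$ and functions $\rho_{\alpha,m}\in C^\infty(\RR^2\times I)$ such that $\mathcal E=I\setminus\bigcup_mI_m$ has Hausdorff dimension zero and
\begin{equation}\label{eq:flat}
\int_{I\cap(E-t,E+t)}|\rho_\alpha(b,E')-\rho_{\alpha,m}(b,E')|\,dE'\le C_{m,l}\,t^l
\end{equation}
for all $l\ge1$, $E\in I_m$, $b\in\RR^2$ and $t>0$.
\end{thm}

In particular, $\partial_EF_\alpha$ exists everywhere on $\RR^2\times I_m$ and equals the smooth function $\rho_{\alpha,m}$ there. Also, $F_\alpha(b,\cdot)$ has a Taylor expansion of every order at each $E\in I\setminus\mathcal E$. By \eqref{eq:ids}, the same statements hold for $\N$.

\subsection{Weakly Coupled Layers}

\begin{thm}\label{thm:weak}
Suppose that Assumptions \ref{as:an} and \ref{as:di} hold. Let $I$ be a bounded open interval such that no Fermi curve $\{k\in\RR^2:\det(\hat h_j(k)-E)=0\}$, with $E\in\overline I$ and $j\in\{1,2\}$, contains a line. Then there is $\lambda_0>0$ such that the LDoS is tame on $I$ for all $|\lambda|\le\lambda_0$.
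\end{thm}

The interval may contain band edges, band crossings and saddle energies of the sheets. It may contain the whole spectrum.

\subsection{Twisted Bilayer Graphene}\label{sec:tbg}
Let $\R$ be spanned by unit vectors $\mathbf a_1,\mathbf a_2$ with $\mathbf a_1\cdot\mathbf a_2=1/2$. Let $O_\theta$ be the rotation by $\theta$, and $J=O_{\pi/2}$. Each sheet has two orbitals, $A$ and $B$. We set $\R_1=\R$, $\R_2=O_\theta\R$, and
\[
\hat h_1(k)=\begin{pmatrix}0&f(k)\\ f(-k)&0\end{pmatrix},\quad f(k)=1+e^{-ik\cdot\mathbf a_1}+e^{-ik\cdot\mathbf a_2},\quad \hat h_2(k)=\hat h_1(O_{-\theta}k).
\]
The interlayer symbol $T_\theta$ may depend on $\theta$. We require that Assumption \ref{as:an} holds uniformly and that $T_\theta\to T_0$ locally uniformly as $\theta\to0$. This covers the usual two-center model $h_{\alpha\alpha'}(x)=t(x+d_\alpha-O_\theta d_{\alpha'})$, where $d_A,d_B$ are the positions of the atoms in the cell.

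\begin{remark}
Theorem \ref{thm:weak} applies to these sheets whenever $\pm1\notin\overline I$. Indeed, along a line with direction $e$, the function $|f|^2$ has the frequencies $|e\cdot\mathbf a_1|$, $|e\cdot\mathbf a_2|$ and $|e\cdot(\mathbf a_1-\mathbf a_2)|$. The largest is the sum of the other two, so it can cancel only if one of them is zero. Then $|f|=|u+e^{i\omega t}|$ with $\omega\ne0$, which is constant only if $u=0$.
\end{remark}

The BM scaling is $\lambda=\beta\theta$ and $E=O(\theta)$, with $\theta\to0$. The zeros of $f$ form two classes modulo $\R^*$, the valleys. Fix a point $K$ in each. The BM Hamiltonian $M(q)$ of the valley $K$ acts on $\ell^2(\mathbb L;\CC^2)$, where $\mathbb L$ consists of the points $l=Jp$ (sheet 1) and $l=J(y-K)$ (sheet 2), with $p,y\in\R^*$. With $\zeta=\nabla f(K)$, its blocks are
\[
M(q)_{ll}=\begin{pmatrix}0&\zeta\cdot(q+l)\\ \bar\zeta\cdot(q+l)&0\end{pmatrix},\qquad M(q)_{Jp,\,J(y-K)}=\beta T_0(K+p-y),
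\]
together with the adjoints of the latter. Its $AB$ component is an operator
\[
D(q)=D_0(q)+\beta U\quad\text{on }\ell^2(\mathbb L),
\]
where $D_0(q)$ is multiplication by $\zeta\cdot(q+l)$ and $U$ is bounded.

We call $\beta$ \emph{magic} if, in one of the valleys, $D(q)$ is invertible for no $q\in\RR^2$. This is the flat band condition of the chiral model \cite{TKV,BEWZ}, although we keep the $AA$ and $BB$ hopping in the Hamiltonian. For $q\notin-\mathbb L$ the operator $UD_0(q)^{-1}$ is compact. Hence the magic values form a closed discrete set that does not contain $0$.

\begin{thm}\label{thm:tbg}
Let $\mathcal C\subset\RR$ be a compact set without magic values, and let $E_0,\tau>0$. There is $\theta_0>0$ such that the following holds. If $0<\theta<\theta_0$ satisfies Assumption \ref{as:di} with $\kappa=\theta^\tau$, and $\lambda=\beta\theta$ with $\beta\in\mathcal C$, then the LDoS of twisted bilayer graphene is tame on $(-E_0\theta,E_0\theta)$.
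\end{thm}

For $\tau=3$, the excluded angles in $(0,\theta_1)$ have measure $O(\theta_1^3)$. Since $E_0$ is arbitrary, the window can contain any fixed number of moir\'e bands.

\subsection{A Finite-Volume Criterion}
Both theorems follow from a criterion in momentum space. For $k\in\RR^2$ define the index set
\[
X_k=\big((k+\R_2^*)\times\A_1\big)\cup\big(\R_1^*\times\A_2\big).
\]
The self-adjoint operator $\Hh(k)$ on $\ell^2(X_k)$ has the nonzero blocks
\[
\Hh(k)_{xx}=\hat h_1(x),\quad \Hh(k)_{yy}=\hat h_2(k-y),\quad \Hh(k)_{xy}=\Hh(k)_{yx}^*=\lambda T(x-y),
\]
for $x\in k+\R_2^*$ (sheet 1) and $y\in\R_1^*$ (sheet 2).

For indices $a,a'$, let $|a-a'|$ be the distance of their positions in the maximum norm. Let $Q_r(a)$ be the set of indices within distance $r$ of an index or point $a$, and $Q_r=Q_r(0)$. A \emph{region} $\Lambda$ consists of the sheet 1 indices in one axis-parallel rectangle and the sheet 2 indices in another. We write $\Hh_\Lambda$ for the restriction to $\Lambda$, and
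\[
G_\Lambda=(\Hh_\Lambda(k)-z)^{-1},\qquad \|G\|_\mu=\max_a\sum_{a'}e^{\mu|a-a'|}|G_{aa'}|.
\]
Norms of inverses that do not exist are infinite. Define the bad set
\[
\B_z(n,s)=\{k\in\RR^2:\ \|G_\Lambda\|_{n^{-1/3}}>e^s\text{ for some region }\Lambda\subset Q_n\}.
\]
Put $\sigma=1/20000$. We say that $\mathbf P(n,z)$ holds if
\[
\mes\big(\ell\cap\B_z(n,s)\big)\le\exp(-s^{1/50})
\]
for every unit segment $\ell\subset\RR^2$ and every $s\in[n^\sigma,n^{1/2}]$. Here $\mes$ denotes length.

\begin{thm}\label{thm:crit}
Suppose that Assumptions \ref{as:an} and \ref{as:di} hold. There are an absolute constant $A>1$ and a number $n_*$, depending only on $\gamma$, $C_0$, $\tau$, $|\A_j|$ and a bound for $\|A_j^{\pm1}\|$, such that the following holds for $n\ge\max\{n_*,\kappa^{-1/(2\tau)}\}$.

(1) For every $z\in\CC$, $\mathbf P(n,z)$ implies $\mathbf P(N,z)$ for all $N\ge n^A$.

(2) If $\mathbf P(n,z)$ holds for all $z$ with real part in a bounded open interval $I$, then the LDoS is tame on $I$.
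\end{thm}

\section{Numerical Consequences}\label{sec:num}
In this section we assume the hypothesis of Theorem \ref{thm:crit}(2). It holds in the settings of Theorems \ref{thm:weak} and \ref{thm:tbg}.

\subsection{Quadrature}
The quadrature estimate of \cite{MLO} requires an analytic observable, and its rate degenerates at zero temperature. The following estimate holds at zero temperature, even in a metal.

\begin{thm}\label{thm:quad}
Let $\alpha\in\A_j$, and let $S_N$ be the uniform $N\times N$ grid in $\Gamma_{j'}$. Then
\[
\sup_{E\in I}\Big|\frac1{N^2}\sum_{b\in S_N}F_\alpha(b,E)-\frac1{|\Gamma_{j'}|}\int_{\Gamma_{j'}}F_\alpha(b,E)\,db\Big|\le Ce^{-N^c}.
\]
\end{thm}

\subsection{Kernel Polynomial Method}
Choose the unit of energy so that $\sup_b\|H(b)\|<1$. Let $\mathsf T_m$ be the Chebyshev polynomials. The approximation of order $P$ with Jackson coefficients \cite{KPM} is
\begin{gather*}
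\rho^P_\alpha(b,E)=\frac1{\pi\sqrt{1-E^2}}\sum_{m=0}^{P-1}(2-\delta_{m0})g_m\mathsf T_m(E)\,[\mathsf T_m(H(b))]_{0\alpha,0\alpha},\\
g_m=\frac{(P-m+1)\cos\frac{\pi m}{P+1}+\sin\frac{\pi m}{P+1}\cot\frac{\pi}{P+1}}{P+1}.
\end{gather*}

\begin{thm}\label{thm:kpm}
For every $E\in(I\setminus\mathcal E)\cap(-1,1)$,
\[
\sup_b|\rho^P_\alpha(b,E)-\partial_EF_\alpha(b,E)|\le C_EP^{-2}.
\]
\end{thm}

After averaging over $b$, this is the quadratic rate that was derived heuristically and observed numerically in \cite{MLO}.

\subsection{Commensurate Approximation}
Replace $\R_2$ by $(1+S)\R_2$, where $S$ is a small matrix, and keep $\lambda$, $h$ and the intralayer coefficients. Define $\N_S$ by \eqref{eq:ids}. If the deformed bilayer is commensurate, $\N_S$ is the integrated DoS of the supercell, averaged over the relative shift.

\begin{thm}\label{thm:cell}
For small $\epsilon$ and $\|S\|\le\epsilon$, we have $\int_I|\N_S-\N|\,dE\le C\epsilon|\log\epsilon|^C$.
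\end{thm}

\section{Proofs}\label{sec:proofs}
The constants $C,c>0$ may change from line to line. We use the following facts throughout.

The operator $\Hh(k)$ depends only on $k$ modulo $\R_2^*$. Translating all indices by $-y$, with $y\in\R_1^*$, turns $\Hh(k)$ into $\Hh(k-y)$. The intersection of a region with a square $Q_r(a)$ is a region, and for large $n$ the square $Q_n$ contains at most $n^C$ regions.

When $k$ varies, we move the sheet 1 indices with it. A region then remains a region, and a bounded displacement changes the weights in $\|\cdot\|_\mu$ by a bounded factor. The matrix $\Hh_\Lambda(k)$ extends holomorphically in $k$. For $|\im k|\le\gamma/2$ and $\mu\le\gamma/2$, it is bounded together with its first derivatives, both in $\|\cdot\|_\mu$ and in operator norm, uniformly in $\Lambda$. The norm $\|\cdot\|_\mu$ is submultiplicative, so Neumann series apply to it. For real $k$ the matrix $G_\Lambda$ is normal, and hence $\|G_\Lambda\|\le\|G_\Lambda\|_\mu$.

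For a block matrix $Y=(Y_{ij})_{i,j=0,1}$ with Schur complement $\Phi=Y_{00}-Y_{01}Y_{11}^{-1}Y_{10}$, we have
\begin{equation}\label{eq:schur}
Y^{-1}=Y_{11}^{-1}+(1-Y_{11}^{-1}Y_{10})\,\Phi^{-1}(1-Y_{01}Y_{11}^{-1}),\qquad \Phi^{-1}=(Y^{-1})_{00}.
\end{equation}

\begin{lemma}[Cartan's estimate]\label{lem:cartan}
Let $\Phi$ be an $m\times m$ matrix function, holomorphic near $\{|t|\le12\delta\}$, with $\|\Phi\|\le e^B$ there and $B\ge1$. Suppose that $\|\Phi(t_1)^{-1}\|\le e^B$ for some complex $t_1$ with $|t_1|\le\delta$. Then, for $s>0$,
\[
\mes\{t\in[-\delta,\delta]:\|\Phi(t)^{-1}\|>e^s\}\le C\delta\,e^{-s/(2mB)}.
\]
\end{lemma}

\begin{proof}
The function $g=\det\Phi/\det\Phi(t_1)$ satisfies $g(t_1)=1$ and $|g|\le e^{2mB}$. By the scalar estimate \cite[Lecture 11, Theorem 4]{Le}, $\log|g|\ge-2mB\log(C/\eta)$ on $|t-t_1|\le2\delta$, outside discs whose radii sum to at most $2\eta\delta$. On the set in question, $\log|g|<2mB-s$.
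\end{proof}

\subsection{Proof of Theorem \ref{thm:reg}}
We drop $\alpha$ and, by taking real parts, assume that $F_n$ is real. Let $\Delta_n=F_{n+1}-F_n$, and let $\Sigma_n$ be the set of endpoints of the $n$th and $(n+1)$st partitions. Between consecutive points of $\Sigma_n$, the function $\Delta_n(b,\cdot)$ is a polynomial of degree at most $n+1$, bounded by $Ce^{-n^c}$. It has $O(n^2)$ intervals of monotonicity in all, so its total variation, including jumps, is at most $Cn^2e^{-n^c}$. Thus $dF_n(b,\cdot)\to dF(b,\cdot)$ in total variation on $I$.

The singular part of $dF_n$ consists of at most $n$ jumps. Since $F$ is continuous, each is at most $Ce^{-n^c}$. Hence $dF(b,\cdot)$ is absolutely continuous on $I$. By translation, the spectral measure of $H(b)$ for any basis vector is $dF_\alpha(b',\cdot)$ for some $\alpha$ and $b'$. This proves (1).

For (2), put $r_n=\exp(-n^{c/2})$ and
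\[
I_m=\{E\in I:\dist(E,\Sigma_n)\ge r_n\text{ for all }n\ge m\}.
\]
Since $\sum_nnr_n^\delta<\infty$ for every $\delta>0$, the set $\mathcal E$ has dimension zero. Choose smooth functions $0\le\chi_n\le1$ that vanish within $r_n/4$ of $\Sigma_n$, equal $1$ at distance at least $r_n/2$, and satisfy $|\chi_n^{(l)}|\le C_lr_n^{-l}$. With primes denoting piecewise derivatives in $E$, we have $\rho=F_m'+\sum_{n\ge m}\Delta_n'$ in $L^1(I)$. Define
\[
\rho_m=\chi_mF_m'+\sum_{n\ge m}\chi_n\Delta_n'.
\]
Only pieces of length at least $r_n/2$ meet the support of $\chi_n$. By Markov's inequality in $E$ and Bernstein's inequality in $b$, the derivatives of order $l$ of $\chi_n\Delta_n'$ are at most $C_l(n^2/r_n)^{l+1}e^{-n^c}$. These bounds are summable, so $\rho_m$ is smooth.

Let $E\in I_m$ and $t\le r_m/2$. Then $\chi_n=1$ on $(E-t,E+t)$ unless $r_n<2t$. The left side of \eqref{eq:flat} is therefore at most $\sum_{r_n<2t}Cn^2e^{-n^c}\le C_lt^l$. Larger $t$ are covered by enlarging the constant. \qed

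\subsection{Proof of Theorem \ref{thm:weak}}
We verify the hypothesis of Theorem \ref{thm:crit}(2). Let $\delta=\gamma/24$. For $k\in\RR^2$, a unit vector $e$ and $E\in\overline I$, the analytic function $t\mapsto\det(\hat h_j(k+te)-E)$ is not identically zero. By periodicity and compactness, its maximum modulus on $[-\delta,\delta]$ is bounded below uniformly. Lemma \ref{lem:cartan} gives
\[
\mes\{k\in\ell:\|(\hat h_j(k)-E)^{-1}\|>e^{s/2}\}\le Ce^{-cs}
\]
for all unit segments $\ell$. The same bound holds with $E$ replaced by any $z$ with $\re z=E$, because $\hat h_j(k)$ is Hermitian.

Apply this to the $O(n^2)$ diagonal blocks that meet $Q_n$ as $k$ runs over $\ell$. If $|\lambda|\le e^{-n}$ and $s\in[n^\sigma,n^{1/2}]$, a Neumann series gives $\|G_\Lambda\|_{n^{-1/3}}\le Ce^{s/2}$ for all $\Lambda\subset Q_n$, outside a set of length $Cn^2e^{-cs}$. So $\mathbf P(n,z)$ holds if $n$ is large. Fix such an $n$ and take $\lambda_0=e^{-n}$. \qed

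\subsection{Proof of Theorem \ref{thm:tbg}}
All constants in this subsection are uniform in $\beta\in\mathcal C$ and $\theta$. We first show that on every complexified line there is a point where the truncated BM Hamiltonian has a bounded resolvent.

\begin{lemma}\label{lem:thomas}
There are $R,C_1$ with the following property. Let $\Lambda\subset\mathbb L$ consist of the sheet 1 points in one rectangle and the sheet 2 points in another, of any orientations. Let $q_0\in\RR^2$, let $e$ be a real unit vector, and let $|E|\le E_0$. Then there is $t\in\CC$ with $|t|\le R$ and
\[
\|(M_\Lambda(q_0+te)-E)^{-1}\|\le C_1.
\]
\end{lemma}

\begin{proof}
A direct calculation gives $\zeta\cdot\zeta=0$ and $\zeta\ne0$. Hence $i\zeta\cdot e=\zeta\cdot e^\perp$ for a real unit vector $e^\perp$ orthogonal to $e$. Put $q_\pm=q_0+(\re t)e\pm(\im t)e^\perp$. Ordering the components by orbital, we get
\begin{equation}\label{eq:AB}
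M_\Lambda(q_0+te)-E=\begin{pmatrix}W_A&D_+\\ D_-^*&W_B\end{pmatrix},\qquad D_\pm=D_\Lambda(q_\pm).
\end{equation}
The entries of $W_A$, $W_B$ and $U$ are bounded by $Ce^{-c|l-l'|}$.

Since $\beta$ is not magic, $D(0)$ has compact resolvent, so $D(q)=D(0)+\zeta\cdot q$ is invertible for almost every real $q$. The set
\[
\mathcal G=\{q\in\RR^2:\|D(q)^{-1}\|\le C_2,\ \|D_0(q)^{-1}\|\le C_2\}
\]
is $J\R^*$-periodic, and has density at least $9/10$ if $C_2$ is large. By Neumann series and compactness, one $C_2$ serves for all $\beta\in\mathcal C$.

Let $q\in\mathcal G$, and suppose that $-q$ is farther than $R_1$ from the eight lines containing the sides of the two rectangles. In the disc of radius $R_1$ about $-q$, each sheet is then either entirely contained in $\Lambda$ or absent from it. The restriction $\widetilde D$ of $D(q)$ to the full sheets that are present has $\|\widetilde D^{-1}\|\le C_2$, since $U$ only couples different sheets. Let $\chi$ be a cutoff supported in the disc, equal to $1$ on the concentric disc of half the radius, with Lipschitz constant $2/R_1$. For $u$ supported in $\Lambda$,
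\begin{align*}
\|\chi u\|&\le C_2\|\widetilde D\chi u\|\le C_2\big(\|D_\Lambda(q)u\|+\|\beta[U,\chi]u\|\big),\\
\|(1-\chi)u\|&\le CR_1^{-1}\|D_0(q)u\|\le CR_1^{-1}\big(\|D_\Lambda(q)u\|+\|u\|\big).
\end{align*}
Since $\|[U,\chi]\|\le C/R_1$, a large fixed $R_1$ gives $\|D_\Lambda(q)^{-1}\|\le C$. Let $w_q$ be multiplication by $1+|l+q|$. From $D_0=D-\beta U$ it follows that $\|D_\Lambda(q)^{-1}w_q\|\le C$ as well.

Suppose that both $q_\pm$ have these properties. By the Schur test,
\[
\|D_+^{-1}W_A(D_-^*)^{-1}\|\le C\|w_{q_+}^{-1}W_Aw_{q_-}^{-1}\|\le C|q_+-q_-|^{-1}\le C|\im t|^{-1}.
\]
Eliminating the $A$ component in \eqref{eq:AB} leaves the matrix $1-D_+^{-1}W_A(D_-^*)^{-1}W_B$. So \eqref{eq:AB} has a uniformly bounded inverse if $|\im t|\ge R_2$, for a large fixed $R_2$.

The maps $t\mapsto q_\pm$ are isometries. For large $R$, both $q_\pm$ lie in $\mathcal G$ on at least half of the disc $|t|\le R$. The other conditions remove a fraction $O((R_1+R_2)/R)$. Hence a suitable $t$ exists.
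\end{proof}

We now verify $\mathbf P(n,z)$ for $n=\theta^{-1/2}$ and $|\re z|\le E_0\theta$. Since $\kappa=n^{-2\tau}$, Theorem \ref{thm:crit} will then apply for small $\theta$. Put $\mu=n^{-1/3}$ and let $s\in[n^\sigma,n^{1/2}]$. Cover a unit segment by $O(n^2)$ segments $\{k_0+\theta te:|t|\le R\}$. It suffices to prove, for each of them and each region $\Lambda\subset Q_{2n}$ of $X_{k_0}$, that
\begin{equation}\label{eq:init}
\mes\{t\in[-R,R]:\|G_\Lambda\|_\mu>e^s\}\le Ce^{-cs},
\end{equation}
because there are at most $n^C$ such pairs.

We may take $k_0$ bounded. By periodicity, the diagonal blocks at $x=k+O_\theta p$ and at $y$ are
\begin{equation}\label{eq:blocks}
\hat h_1\big(k+(O_\theta-1)p\big)\quad\text{and}\quad\hat h_1\big(O_{-\theta}k+(1-O_{-\theta})y\big).
\end{equation}
On $\Lambda$ these arguments lie within $C\theta n=C\theta^{1/2}$ of $k_0$. Suppose first that the distance from $k_0$ to the zeros of $f$ exceeds a large multiple of $\theta n$. Then all the blocks have eigenvalues of modulus at least $c\theta n$, and a Neumann series shows that the set in \eqref{eq:init} is empty.

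Otherwise $k_0$ is, modulo $\R_2^*$, within $C\theta n$ of one of the two points $K$. Translation by $-y$ replaces $k_0$ by $k_0+(O_\theta-1)y$ modulo $\R_2^*$. We may therefore assume that $k_0=K+\theta q_0$ with $|q_0|\le C$, and that $\Lambda\subset Q_{Cn}$.

Split $\Lambda$ into $\Lambda_0=\Lambda\cap Q_L$ and $\Lambda_1=\Lambda\setminus Q_L$, where $L$ is a large constant. On $\Lambda_1$ and at $t=0$, the blocks \eqref{eq:blocks} have eigenvalues of modulus at least $c\theta L$. Hence, for complex $|t|\le12R$,
\[
\|G_{\Lambda_1}\|+\|G_{\Lambda_1}\|_\mu\le C/(\theta L),
\]
with $C$ independent of $L$. Write $\re z=\theta E$, and let $\Phi(t)$ be the Schur complement of $\theta^{-1}\Hh_\Lambda-E$ on $\Lambda_0$. Expanding \eqref{eq:blocks} with $O_\theta=1+\theta J+O(\theta^2)$ gives
\[
\Phi(t)=M_{\Lambda_0}(q_0+te)-E+O(1/L)+o(1),
\]
where $o(1)\to0$ uniformly as $\theta\to0$ for fixed $L$. Choose first $L$ large and then $\theta$ small. By Lemma \ref{lem:thomas}, $\|\Phi(t_1)^{-1}\|\le2C_1$ for some $|t_1|\le R$.

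The size and norm of $\Phi$ are bounded independently of $\theta$. Lemma \ref{lem:cartan} gives $\|\Phi(t)^{-1}\|\le e^{s/2}$ for $t\in[-R,R]$ outside a set of length $Ce^{-cs}$. For these $t$, self-adjointness and \eqref{eq:schur} give
\[
\|G_\Lambda\|\le\|(\Hh_\Lambda-\theta E)^{-1}\|\le Ce^{s/2}/\theta.
\]
Now use \eqref{eq:schur} for $\Hh_\Lambda-z$. Since $\Lambda_0$ has bounded diameter, we obtain $\|G_\Lambda\|_\mu\le Ce^{s/2}/\theta\le e^s$. This proves \eqref{eq:init}. \qed

\subsection{Proof of Theorem \ref{thm:crit}(1)}
Fix $z$ and omit it from the notation. Constants depend only on the data listed in the theorem. For $s\le\mu r/8$, call an index $a$ \emph{$(r,\mu,s)$-regular} if $\|G_\Lambda\|_\mu\le e^s$ for every region $\Lambda\subset Q_r(a)$. If $s=\mu r/8$, we say \emph{$(r,\mu)$-regular}. We always have $\mu\le\gamma/2$ and $\mu r$ large.

Let $\Lambda$ be a region, $g=(\Hh_\Lambda-z)u$, and $\Lambda'\subset\Lambda$. Then
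\begin{equation}\label{eq:geo}
u|_{\Lambda'}=G_{\Lambda'}\big(g|_{\Lambda'}-\Hh_{\Lambda',\Lambda\setminus\Lambda'}u\big).
\end{equation}
Let $w>0$ be a weight such that $\log w$ has Lipschitz constant at most $\mu/2$. If $a\in\Lambda$ is $(r,\mu,s)$-regular, \eqref{eq:geo} with $\Lambda'=\Lambda\cap Q_r(a)$ gives
\begin{equation}\label{eq:loc}
w(a)|u(a)|\le e^s\|wg\|_\infty+e^{-\mu r/4}\|wu\|_\infty.
\end{equation}
Here we used $\|G_{\Lambda'}\Hh\|_\mu\le Ce^s$ and $Ce^{s-\mu r/2}\le e^{-\mu r/4}$.

\begin{lemma}\label{lem:decay}
(1) If all indices of a region $\Lambda$ are $(r,\mu,s)$-regular, then $\|G_\Lambda\|_{\mu/2}\le2e^s$.

(2) Let $r$ be large, $R=r^{5/4}$ and $\mu\ge r^{-1/100}$. Let $\Lambda$ be a region in a square of radius $R$, such that $\|G_{\Lambda'}\|\le\exp(R^{3/4})$ for all regions $\Lambda'\subset\Lambda$. Suppose that the indices of $\Lambda$ that are not $(r,\mu)$-regular can be covered by at most $R/(100r)$ squares of radius $5r$. Then $\|G_\Lambda\|_{\mu/2}\le e^{\mu R/16}$.
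\end{lemma}

\begin{proof}
Fix $a\in\Lambda$. If $w(a)=1$ and $\|wu\|_\infty\le B\|wg\|_\infty$ for all $u$, then $G_\Lambda$ exists and $\sum_{a'}|G_{\Lambda,aa'}|/w(a')\le B$. For (1), use \eqref{eq:loc} with $w(a')=e^{-\mu|a-a'|/2}$.

For (2), let $V$ be the union of the intervals $[\,|\bar a-a|,|\bar a-a|+r]$ over all irregular $\bar a\in\Lambda$. Then $\mes V\le11R/100$. Put
\[
w(a')=e^{-\phi(|a'-a|)},\qquad\phi(x)=\tfrac\mu2\mes([0,x]\setminus V).
\]
At regular indices we have \eqref{eq:loc} with $s=\mu r/8$. Let $\bar a$ be irregular, and let $x+r$ be the right endpoint of the component of $V$ containing $|\bar a-a|$. Put $\Lambda'=\Lambda\cap Q_x(a)$. Then $\bar a\in\Lambda'$, and $w\ge w(\bar a)$ on $\Lambda'$. Each index of $\Lambda\setminus\Lambda'$ is either regular or farther than $r$ from $\Lambda'$. We insert \eqref{eq:loc} into \eqref{eq:geo} for indices of the first kind, and use $\|\Hh\|_\mu\le C$ for those of the second kind. This yields
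\[
w(\bar a)|u(\bar a)|\le CR\,e^{R^{3/4}}\big(e^{\mu r/8}\|wg\|_\infty+e^{-\mu r/4}\|wu\|_\infty\big).
\]
Since $R^{3/4}=r^{15/16}$ and $\mu r\ge r^{0.99}$, the coefficient of $\|wu\|_\infty$ is less than $1/2$. So we may take $B=CR\exp(R^{3/4}+\mu r/8)$. Finally $\phi(x)\ge\mu x/2-0.055\mu R$, and $Be^{0.055\mu R}\le e^{\mu R/16}$.
\end{proof}

From now on assume $\mathbf P(n)$ and $\kappa\ge n^{-2\tau}$. Put
\[
\mu=n^{-1/3},\qquad s_0=n^\sigma,\qquad s_1=n^{1/200},\qquad s_2=n^{1/2},
\]
so that $s_1^{1/50}=s_0^2$ and $s_2^{1/50}=s_1^2$. Call an index \emph{resonant} if it is not $(n/4,\mu,3s_1)$-regular. The next lemma says that the number of resonant indices in a square grows more slowly than its side length.

\begin{lemma}\label{lem:count}
There is an absolute constant $C_*\ge1$ with the following property. Fix $A'>1$, and let $n$ be large and $n\le r\le n^{A'}$. Then, for every $k$, any square $Q_{3r}(a)$ contains at most $n^{C_*}r^{2/3}$ resonant indices.
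\end{lemma}

\begin{proof}
\emph{Step 1: a semialgebraic resonant set.} Let $\mathcal K$ be a fixed closed square, of side at least $2$, containing $\Gamma_1^*$ and $\Gamma_2^*$. Let $\Lambda_n$ be the subset $Q_{n/2}$ of $X_0$, moved with $k\in\mathcal K$. Truncating Chebyshev series, we find a Hermitian matrix $\Ht(k)$ on $\Lambda_n$, with polynomial entries of degree at most $Cn$, such that
\begin{equation}\label{eq:poly}
\|\Ht(k)-\Hh_{\Lambda_n}(k)\|_\mu\le e^{-n}\qquad(k\in\mathcal K).
\end{equation}
For each region $\Lambda\subset\Lambda_n$ and $a',a''\in\Lambda$, consider the real polynomial
\[
P(k)=e^{2\mu|a'-a''|}\big|\adj(\Ht_\Lambda(k)-z)_{a'a''}\big|^2-e^{4s_1}\big|\det(\Ht_\Lambda(k)-z)\big|^2,
\]
where the distance is measured at $k=0$. The number and degrees of these polynomials are at most $n^C$, with an absolute exponent. Let $S$ be the set of $k\in\mathcal K$ at which some $P$ is nonnegative. Cramer's rule and Neumann series give:
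\begin{itemize}
\item[(a)] if $k\in\mathcal K\setminus S$, then $\|G_\Lambda\|_\mu\le e^{3s_1}$ for all regions $\Lambda\subset\Lambda_n$;
\item[(b)] $S\subset\B(n,s_1)$;
\item[(c)] every point within $e^{-2s_0}$ of $S$ lies in $\B(n,s_0)$.
\end{itemize}
For (c), note that if $k'\notin\B(n,s_0)$ and $k\in\mathcal K$ is within $e^{-2s_0}$ of $k'$, then $\|(\Ht_\Lambda(k)-z)^{-1}\|_\mu\le Ce^{s_0}$ for all $\Lambda$, so all $P(k)<0$.

Given a resonant index in $Q_{3r}(a)$, choose a nearest $y\in\R_1^*$. For each such $y$ choose one $x\in\R_2^*$ with $k+x-y\in\mathcal K$. By translation and (a), $k+x-y\in S$. It suffices to count the resulting set $\mathcal V\subset S$. By Assumption \ref{as:di}, its points are separated by $d=cn^{-2\tau}r^{-\tau}<1$. This is at least a fixed negative power of $n$.

\emph{Step 2: convex position.} Put $\eta=2e^{-s_0^2}$. By (b) and $\mathbf P(n)$, the set $S$ contains no segment of length $\eta$. So no $P$ vanishes identically, and each point of $S$ lies within $\eta$ of some set $\{P=0\}\cap\mathcal K$. These sets are contained in $S$. Cut their irreducible components at singular points, inflection points and points of slope $\pm1$, treating lines separately. By B\'ezout's theorem we obtain $n^C$ points and arcs. After exchanging or reflecting coordinates, each arc is the graph of a convex function with slopes in $[-1,1]$.

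Each of the points is within $\eta$ of at most one element of $\mathcal V$. Fix an arc, and let $v_1,\dots,v_m$ be the elements of $\mathcal V$ within $\eta$ of it, ordered by abscissa. Let $v_i'$ be nearest points on the arc. Consecutive abscissae differ by at least $d/2$. We claim that the slopes of the chords $v_iv_{i+1}$ are strictly increasing.

If not, two consecutive chords $v'_{i-1}v'_i$ and $v'_iv'_{i+1}$ have slopes differing by at most $C\eta/d$. The height of the chord $v'_{i-1}v'_{i+1}$ above the arc is a nonnegative concave function. It is at most $C\eta/d$ at the abscissa of $v_i'$, hence at most $C\eta/d^2<e^{-2s_0}$ everywhere. By (c), this chord lies in $\B(n,s_0)$. Its length is at least $d>\exp(-s_0^{1/50})$, which contradicts $\mathbf P(n)$. Thus $v_1,\dots,v_m$ lie on the graph $\mathcal S$ of a strictly convex function.

\emph{Step 3: incidences.} We use the Szemer\'edi--Trotter theorem in the following form \cite{Sz}. Given $N_1$ points and $N_2$ simple plane curves, any two of which meet at most once, the number of incidences is at most $C((N_1N_2)^{2/3}+N_1+N_2)$.

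Let $\mathcal W$ be the set of points $x-y\in\mathcal K$ with $x\in\R_2^*$, $y\in\R_1^*$ and $|y|\le r$. It has between $cr^2$ and $Cr^2$ elements. The sum set $\{v_1,\dots,v_m\}+\mathcal W$ consists of points $k+x-y\in\mathcal K+\mathcal K$ with $y$ within $Cr$ of $a$, so it has at most $Cr^2$ elements. Each curve $\mathcal S+w$, $w\in\mathcal W$, contains $m$ of them. Distinct translates of a strictly convex graph meet at most once. Therefore $mr^2\le Cr^{8/3}$. Summing over the arcs proves the lemma.
\end{proof}

\begin{lemma}\label{lem:norm}
Let $n$ and $r$ be as in Lemma \ref{lem:count}, and let $\ell$ be a unit segment. Let $\Lambda$ be a region that lies in a square of radius $2r$ for one $k\in\ell$. Then
\[
\mes\{k\in\ell:\|G_\Lambda\|>\exp(r^{3/4})\}\le C\exp\big(-r^{1/12}n^{-C_*-1}\big).
\]
\end{lemma}

\begin{proof}
Put $\delta=e^{-5s_1}$, and cover $\ell$ by at most $1/\delta$ segments $\{k_0+te:|t|\le\delta\}$ with $k_0\in\ell$. Fix one of them. Let $\Pi$ be the spectral projection of $\Hh_\Lambda(k_0)$ for the eigenvalues within $e^{-4s_1}$ of $z$. If $u\in\operatorname{Ran}\Pi$ vanishes at all resonant indices, then \eqref{eq:loc} with $w=1$ gives
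\[
\|u\|_\infty\le2e^{3s_1}\|(\Hh_\Lambda-z)u\|_2\le Cre^{-s_1}\|u\|_\infty,
\]
so $u=0$. By Lemma \ref{lem:count}, the rank of $\Pi$ is at most $n^{C_*}r^{2/3}$.

For complex $|t|\le12\delta$, the compression of $\Hh_\Lambda(k_0+te)-z$ to $\ker\Pi$ has inverse bounded by $2e^{4s_1}$. If $\Pi=0$, this segment contributes nothing. Otherwise let $\Phi(t)$ be the Schur complement on $\operatorname{Ran}\Pi$. Then
\[
\|\Phi\|\le Ce^{4s_1},\qquad\|G_\Lambda\|\le Ce^{8s_1}(1+\|\Phi^{-1}\|).
\]
Since $Cr^2e^{-s_1^2}<\delta$, property $\mathbf P(n)$ provides $t_1\in[-\delta,\delta]$ such that $k_0+t_1e-y\notin\B(n,s_2)$ for all $y\in\R_1^*$ within a bounded distance of $\Lambda$. At this point all indices of $\Lambda$ are $(n/4,\mu,s_2)$-regular. Lemma \ref{lem:decay}(1) gives $\|\Phi(t_1)^{-1}\|\le\|G_\Lambda\|\le2e^{s_2}$. Apply Lemma \ref{lem:cartan} with $B=2s_2$ and $s=r^{3/4}/2$, and sum over the segments.
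\end{proof}

We can now prove Theorem \ref{thm:crit}(1). Take $A=1000(C_*+1)/\sigma$ and $A'=A^2$. By iteration, it suffices to prove $\mathbf P(N)$ for $n^A\le N\le n^{A^2}$. Fix $s\in[N^\sigma,N^{1/2}]$ and a unit segment $\ell$. Then $n^{C_*+1}\le s^{1/1000}$. For $0\le i\le6$ put
\[
r_i=s^{(4/5)^{6-i}},\qquad\mu_i=2^{-i-1}\mu.
\]
We have $r_{i+1}=r_i^{5/4}$, $s^{0.26}\le r_0\le s^{0.27}$, $r_1^{1/12}\ge s^{0.027}$ and $\mu_i\ge r_i^{-1/100}$. By Lemma \ref{lem:norm}, we can remove from $\ell$ a set of length
\[
N^C\exp(-s^{0.026})\le\exp(-s^{1/50})
\]
so that, for the remaining $k$ and $1\le i\le6$, every region in $Q_{2N}$ that lies in a square of radius $r_i$ satisfies $\|G_\Lambda\|\le\exp(r_i^{3/4})$. Fix such a $k$.

We claim: if $Q_{2r_i}(a)\subset Q_{2N}$ and $a$ is not $(r_i,\mu_i)$-regular, then $Q_{2r_i}(a)$ contains at least $100^{-i}r_i/r_0$ resonant indices. For $i=0$ this follows from Lemma \ref{lem:decay}(1). Suppose that it holds for $i$, and that $a$ is not $(r_{i+1},\mu_{i+1})$-regular. Among the indices of $Q_{r_{i+1}}(a)$ that are not $(r_i,\mu_i)$-regular, take a maximal family with mutual distances greater than $5r_i$. By Lemma \ref{lem:decay}(2), it has more than $r_{i+1}/(100r_i)$ members. The squares of radius $2r_i$ about them are disjoint and lie in $Q_{2r_{i+1}}(a)$. This proves the claim for $i+1$.

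For $i=6$ the claim would give $100^{-6}s^{0.73}$ resonant indices, whereas Lemma \ref{lem:count} allows at most $s^{0.67}$. Hence every index of $Q_N$ is $(s,\mu_6)$-regular. By Lemma \ref{lem:decay}(1), every region in $Q_N$ satisfies $\|G_\Lambda\|_{\mu_6/2}\le2e^{\mu_6s/8}\le e^s$. Since $\mu_6/2\ge N^{-1/3}$, this proves $\mathbf P(N)$. \qed

\subsection{Proof of Theorem \ref{thm:crit}(2)}
By part (1), $\mathbf P(n,z)$ holds for all large $n$, uniformly for $\re z\in I$. Constants may now depend on the bilayer and on $I$. Fix $\alpha\in\A_j$. Let $o\in X_k$ be the index $(k,\alpha)$ if $j=1$, and $(0,\alpha)$ if $j=2$. Write $\one_E=\one_{(-\infty,E]}$ and define
\[
c_p(E)=\frac1{|\Gamma_j^*|}\int_{\Gamma_j^*}\big[\one_E(\Hh(k))\big]_{o+p,o}\,dk,\qquad p\in\R_{j'}^*.
\]
The following lemma is a form of Aubry duality. For $p=0$ it is the momentum space formula of \cite{MCLO}.

\begin{lemma}\label{lem:dual}
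The Fourier series of $F_\alpha(\cdot,E)$ is $\sum_pc_p(E)e^{-ip\cdot b}$. This does not require Assumption \ref{as:di}.
\end{lemma}

\begin{proof}
For $u\in\ell^1(X_k)$ define a bounded function on the two sheets by
\[
(\mathcal J_ku)(R)=\begin{cases}|\Gamma_1|^{1/2}\sum_xu(x)e^{ix\cdot(R-b)}&\text{on sheet 1},\\ |\Gamma_2|^{1/2}\sum_yu(y)e^{i(k-y)\cdot R-iy\cdot b}&\text{on sheet 2}.\end{cases}
\]
Poisson summation gives $H(b)\mathcal J_k=\mathcal J_k\Hh(k)$. The vector $\delta_{0\alpha}$ is the average over $k\in\Gamma_j^*$ of $|\Gamma_1|^{-1/2}e^{ik\cdot b}\mathcal J_k\delta_o$ if $j=1$, and of $|\Gamma_2|^{-1/2}\mathcal J_k\delta_o$ if $j=2$. Hence, for every polynomial $g$,
\[
[g(H(b))]_{0\alpha,0\alpha}=\sum_p\frac{e^{-ip\cdot b}}{|\Gamma_j^*|}\int_{\Gamma_j^*}[g(\Hh(k))]_{o+p,o}\,dk.
\]
On both sides, each Fourier coefficient is the integral of $g$ against a compactly supported complex measure. These measures agree on polynomials, so they are equal.
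\end{proof}

Let $\Lambda_n$ and $\Ht$ be as in \eqref{eq:poly}, and extend $\Ht$ by zero to $\ell^2(X_k)$. Put $\epsilon_n=\exp(-n^{1/100})$ and $\eta_n=e^{-2\sqrt n}$.

\begin{lemma}\label{lem:fermi}
For $E\in I$ and large $n$,
\begin{align}
\int_{\Gamma_j^*}\big\|\one_{[E-\eta_n,E+\eta_n]}(\Hh(k))\delta_o\big\|\,dk&\le C\epsilon_n,\label{eq:mod}\\
\int_{\Gamma_j^*}\big\|\one_E(\Hh(k))\delta_o-\one_E(\Ht(k))\delta_o\big\|\,dk&\le Cn\epsilon_n.\label{eq:trunc}
\end{align}
\end{lemma}

\begin{proof}
Let $z=E+it$. By Fubini's theorem, $\B_z(n,\sqrt n)\cap\Gamma_j^*$ has area at most $C\epsilon_n$. Call the other $k\in\Gamma_j^*$ good for $t$. For them, $v=G_{\Lambda_n}\delta_o$ satisfies $\|v\|\le e^{\sqrt n}$ and $|v(a)|\le\exp(\sqrt n-n^{-1/3}|a-o|)$. Therefore
\begin{equation}\label{eq:res}
\|(Y-z)v-\delta_o\|\le\exp(-n^{3/5})\qquad\text{for }Y=\Hh(k)\text{ and }Y=\Ht(k).
\end{equation}
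Let $g$ be a Borel function with $|g(x)|\le\min\{1,\eta_n/|x-E|\}$. If $k$ is good for $t=0$, then
\begin{equation}\label{eq:near}
\|g(Y)\delta_o\|\le\eta_n\|v\|+\|(Y-E)v-\delta_o\|\le\epsilon_n.
\end{equation}
This proves \eqref{eq:mod}. It also allows us to replace $\one_E$ in \eqref{eq:trunc} by
\[
\frac12-\frac1\pi\arctan\frac{x-E}{\eta_n}=\frac12-\frac1{2\pi}\int_{|t|>\eta_n}\frac{dt}{x-E-it},
\]
where the integral is a principal value at infinity. Put
\[
\Delta(k,t)=\|(\Hh(k)-z)^{-1}\delta_o-(\Ht(k)-z)^{-1}\delta_o\|.
\]
We always have $\Delta\le\min\{2/|t|,C/t^2\}$. If $k$ is good for $t$, then $\Delta\le2\exp(-n^{3/5})/|t|$ by \eqref{eq:res}. Thus $\int\Delta\,dk\le C\min\{\epsilon_n/|t|,t^{-2}\}$. Integrating the first bound over $\eta_n<|t|<e^n$ and the second over $|t|\ge e^n$ gives \eqref{eq:trunc}.
\end{proof}

It remains to study the polynomial matrix $\Ht$. A semialgebraic set has \emph{complexity} at most $D$ if it is a Boolean combination of sign conditions on at most $D$ polynomials of degree at most $D$. The complexity of a function is that of its graph. We use two standard facts, valid in any fixed number of variables \cite[Chapters 5, 11 and 14]{BPR}. First, projection increases complexity at most polynomially, and hence so do products and compositions of boundedly many functions. Second, $D$ polynomials of degree at most $D$ admit a cylindrical decomposition into $D^C$ cells of complexity $D^C$, on each of which they have constant signs. Neither bound depends on the coefficients.

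\begin{lemma}\label{lem:semi}
Let $D,m\ge2$, and let $f:[0,1]^3\to[-1,1]$ be semialgebraic of complexity at most $D$. Then $[0,1]$ can be divided into $(Dm)^C$ intervals with the following property. Each interval either has length at most $2^{-m}$, or in its interior the function $E\mapsto\int_{[0,1]^2}f(E,k)\,dk$ is within $(Dm)^C2^{-m}$ of a polynomial of degree less than $m$. The constant $C$ is absolute.
\end{lemma}

\begin{proof}
\emph{Step 1: one interval.} Let $g$ be smooth on $(0,1)$, with $|g|\le1$, and suppose that $g^{(m)}$ and $g^{(m+1)}$ have constant signs. Let $d=\min\{t,1-t\}$. On one side of $t$ we have $|g^{(m)}|\ge|g^{(m)}(t)|$. The $m$th finite difference with step less than $d/m$ on that side is at most $2^m$ in modulus, which gives
\[
|g^{(m)}(t)|\le(2m/d)^m.
\]
Divide $[2^{-m},1-2^{-m}]$ into $Cm$ intervals, each at most $1/12$ as long as its distance from $\{0,1\}$. On each of them, interpolation at the $m$ Gauss nodes has error at most $(2m/12)^m/m!\le2^{-m}$. Integrating, we obtain $Cm^2$ nodes $t_i$ and weights $w_i\in[0,1]$, independent of $g$, with
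\begin{equation}\label{eq:gauss}
\Big|\int_0^1g-\sum_iw_ig(t_i)\Big|\le3\cdot2^{-m}.
\end{equation}

\emph{Step 2: parameters.} Let $g(u,t)$ be semialgebraic of complexity at most $D$ on $[0,1]^{q}\times[0,1]$, with $q\le2$ and $|g|\le1$. Take a cylindrical decomposition in the variables $(u,t,y)$ for the polynomials defining the graph $y=g(u,t)$ and all their $y$-derivatives. On each cell of the graph, one of these polynomials satisfies $P=0$ and $P_y\ne0$. There $g$ is smooth in $t$ along intervals, and implicit differentiation gives $\partial_t^lg=P_l/P_y^{2l-1}$ for polynomials $P_l$ of degree at most $2lD$.

Refine the decomposition by all $P_m$ and $P_{m+1}$. Apart from finitely many $t$ for each $u$, the domain splits into $(Dm)^C$ bands
\[
\{u\in Z,\ \xi(u)<t<\xi'(u)\},
\]
on which $\partial_t^mg$ and $\partial_t^{m+1}g$ have constant signs. By \eqref{eq:gauss}, $\int_0^1g(u,t)\,dt$ is within $3\cdot2^{-m}$ of the sum of the functions
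\[
w_i\one_Z(u)\,(\xi'(u)-\xi(u))\;g\big(u,\xi(u)+t_i(\xi'(u)-\xi(u))\big)
\]
over all bands and nodes. There are $(Dm)^C$ of these. Each is bounded by $1$ and has complexity $(Dm)^C$.

\emph{Step 3.} Apply Step 2 to $f$, and then to each resulting term separately. Up to an error $(Dm)^C2^{-m}$, the integral of $f$ becomes a sum of $(Dm)^C$ functions of $E$, each bounded by $1$ and of complexity $(Dm)^C$. For each of them, use the decomposition of Step 2 with $q=0$ and the interpolation of Step 1. Finally take the common refinement of the partitions.
\end{proof}

We now finish the proof of Theorem \ref{thm:crit}(2). The vector $\one_E(\Ht)\delta_o$ is supported in $\Lambda_n$, and $o+p\notin\Lambda_n$ if $n=|p|$ is large. So \eqref{eq:trunc} gives
\begin{equation}\label{eq:cp}
\sup_{E\in I}|c_p(E)|\le C\exp(-|p|^{1/200}).
\end{equation}
By \eqref{eq:mod}, each $c_p$ is continuous on $I$. Thus the series in Lemma \ref{lem:dual} has a continuous sum $F^\sharp$ on $\RR^2\times I$. For $\varphi\in C_c(I)$, the integral $\int\varphi(E)F_\alpha(b,E)\,dE$ is a matrix element of a continuous function of $H(b)$, so it is continuous in $b$. It has the same Fourier coefficients as $\int\varphi F^\sharp dE$, and hence equals it for every $b$. Since $F_\alpha$ is right continuous in $E$, we conclude that $F_\alpha=F^\sharp$ everywhere on $\RR^2\times I$.

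Next, view $\Ht(k)$ as a matrix on $\Lambda_n$ and let $P(k,x)=\det(x-\Ht(k))$. Take a cylindrical decomposition for $P$ and its $x$-derivatives. Over each of its $n^C$ cells in the $k$-plane, the distinct eigenvalues are semialgebraic functions $x_i(k)$ of complexity $n^C$, with constant multiplicities $l_i$. The eigenprojection is the residue of the resolvent, namely
\[
l_i\,\frac{\partial_x^{l_i-1}\adj(x-\Ht(k))}{\partial_x^{l_i}P(k,x)}\bigg|_{x=x_i(k)}.
\]
Therefore the real and imaginary parts of $[\one_E(\Ht(k))]_{o+p,o}$ are sums of $n^C$ semialgebraic functions of $(E,k)$, each bounded by $1$ and of complexity $n^C$.

After an affine change of variables, apply Lemma \ref{lem:semi} with $m=n$ to each of these functions, for all $|p|\le n$. Together with \eqref{eq:trunc}, this divides $I$ into $n^C$ intervals of two kinds. On those of the first kind, each $c_p$ with $|p|\le n$ is within $Cn\epsilon_n$ of a polynomial of degree less than $n$. Those of the second kind have length at most $C2^{-n}\le\eta_n$, and there $c_p$ is within $C\epsilon_n$ of a constant by \eqref{eq:mod}. Sum over $|p|\le n$ and bound the tail by \eqref{eq:cp}. We obtain an approximation of $F_\alpha$ with $n^C$ pieces and error $Ce^{-n^c}$. Taking a common partition for all $\alpha$ and renaming $n^C$ as $n$ gives Definition \ref{def:tame}. \qed

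\subsection{Proof of Theorem \ref{thm:quad}}
The grid $S_N$ integrates $F_{\alpha,n}(\cdot,E)$ exactly if $n\le cN$. The estimate follows from Definition \ref{def:tame}, and extends to the partition points by continuity. \qed

\subsection{Proof of Theorem \ref{thm:kpm}}
Write $E=\cos\phi$ with $0<\phi<\pi$. Transfer the LDoS to $(0,\pi)$ by $\arccos$, and extend it to an even measure $\omega_b$ on the circle. Then $\rho_\alpha^P(b,E)\sin\phi=(\mathsf K_P*\omega_b)(\phi)$, where $\mathsf K_P$ is the Fej\'er--Korovkin kernel
\[
\mathsf K_P(t)=\frac1{2\pi}\sum_{|m|<P}g_{|m|}e^{imt}=\frac{\sin^2\frac\pi{P+1}}{\pi(P+1)}\cdot\frac{\cos^2\frac{(P+1)t}2}{(\cos t-\cos\frac\pi{P+1})^2}.
\]
It is even, has integral $1$, and satisfies $0\le\mathsf K_P(t)\le C\min\{P,P^{-3}t^{-4}\}$ for $|t|\le\pi$. By \eqref{eq:flat}, $\omega_b$ is the sum of a smooth density, whose value at $\phi$ is $\partial_EF_\alpha(b,E)\sin\phi$, and a measure whose total variation on $[\phi-t,\phi+t]$ is at most $Ct^5$. All bounds are uniform in $b$. The smooth part has error at most $C\int t^2\mathsf K_P\le CP^{-2}$. The remainder contributes at most $CP^{-3}$. \qed

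\subsection{Proof of Theorem \ref{thm:cell}}
By Lemma \ref{lem:dual}, $\N$ and $\N_S$ are weighted sums of the coefficients $c_0$ of the two bilayers. The weights and the cell $\Gamma_2^*$ change by $O(\epsilon)$. Let $\Hh_S(k)$ be the momentum space operator of the deformed bilayer, and identify its index $k+(1+S)^{-T}p$ with $k+p$. For $v$ supported in $\Lambda_n$, Assumption \ref{as:an} gives $\|(\Hh_S-\Hh)v\|\le Cn\epsilon\|v\|$.

Let $d(k,E)$ be the distance from $E$ to the spectrum of $\Hh_{\Lambda_n}(k)$. The vector $v$ in Lemma \ref{lem:fermi} has $\|v\|\le1/d$. So \eqref{eq:res} and \eqref{eq:near} hold for $Y=\Hh_S(k)$ with the additional term $Cn\epsilon/d$, and the proof of that lemma gives
\[
|\N_S(E)-\N(E)|\le C\epsilon+Cn\epsilon_n+C\int_{\mathcal K}\min\{1,n^2\epsilon/d(k,E)\}\,dk.
\]
Since $\Hh_{\Lambda_n}(k)$ has $O(n^2)$ eigenvalues, the integral of the last term over $I$ is at most $Cn^4\epsilon|\log\epsilon|$. Take $n=|\log\epsilon|^{200}$. \qed

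\section{Conclusion}
Theorems \ref{thm:reg}--\ref{thm:tbg} show that two main conclusions of Bloch theory survive in incommensurate bilayers, including twisted bilayer graphene at strong moir\'e coupling. The spectrum is purely absolutely continuous, and the density of states is smooth outside a very small set of energies. The finite set of Van Hove energies of a crystal is replaced by a set $\mathcal E$ of dimension zero.

We have not determined $\mathcal E$. It may be dense, since each interlayer resonance can create a new saddle point, and we do not claim that the density is continuous on any interval. The thresholds $\lambda_0$ and $\theta_0$ given by the proof are far below experimental values. The exactly magic couplings, straight Fermi lines, and stacks of three or more layers are not covered.

\end{document}
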